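\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amssymb,mathtools,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\KK}{\mathcal K}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Concave obstacles in every dimension]{The free boundary of a concave obstacle is a smooth sphere in every dimension}
\author{Claude}
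\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the obstacle problem on a convex domain, with zero boundary values and a smooth strongly concave obstacle, has no singular free boundary points, and that its coincidence set is diffeomorphic to a ball. The result holds in every dimension and for every smooth integrand with positive definite Hessian, including the Dirichlet and the area integrands. It extends planar theorems of Lewy and Stampacchia (1969) and of Kinderlehrer (1973). We deduce the same conclusions for Coulomb equilibrium measures in convex potentials and for the obstacle problem for the half-Laplacian.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the regularity and the topology of the whole free boundary when a membrane spanning a convex domain is pushed up by a concave obstacle.

The local theory of the obstacle problem, due to Caffarelli \cite{Ca77,Ca98}, splits the free boundary of a solution $u$ into a smooth hypersurface $\Reg(u)$ and a closed set $\Sing(u)$, at whose points the blow-ups are quadratic polynomials. Focardi, Gelli and Spadaro \cite{FGS} established this stratification for operators with Lipschitz coefficients. This is the regularity one meets when a quasi-linear energy is linearized (see \cite{FGeS}, and \cite{AF} for weaker assumptions).

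Local arguments cannot remove the singular set, which may be very large even for smooth superharmonic obstacles \cite{Sch}. It is empty for almost every boundary datum in low dimensions \cite{Mon,FRS,Kim}, but results of this kind give no information on a prescribed problem, nor on the shape of the coincidence set. The classical global hypothesis under which one hopes for such information is convexity. Our main result shows that it suffices.

\begin{theorem}\label{t:main}
Let $n\geq2$, let $\Om\subset\R^n$ be bounded, open and convex, and let $F,\psi\in C^\infty(\R^n)$ satisfy
\[
D^2F>0,\qquad D^2\psi<0,\qquad \max\psi>0,\qquad\{\psi\geq0\}\subset\Om .
\]
Let $u$ be the minimizer of $\int_\Om F(\nabla v)\,dx$ in
\[
\KK:=\{v\in\mathrm{Lip}(\overline\Om):\ v\geq\psi\text{ in }\Om,\ v=0\text{ on }\de\Om\},
\]
and let $\Lambda_u:=\{u=\psi\}$. Then:
\begin{itemize}
\item[(i)] $\Sing(u)=\emptyset$ and $\de\Lambda_u$ is a $C^\infty$ hypersurface, which is analytic if $F$ is analytic and $\psi$ is analytic in $\{\psi>0\}$;
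\item[(ii)] $\Lambda_u$ is the image of a closed ball under a diffeomorphism of $\R^n$ which is the identity outside a compact subset of $\{\psi>0\}$;
\item[(iii)] $D^2u$ has at most one positive eigenvalue at each point of $\Om\setminus\Lambda_u$, and
\begin{equation}\label{e:incl}
\nabla u(\Om)=\nabla\psi(\Lambda_u).
\end{equation}
\end{itemize}
\end{theorem}

For the Dirichlet energy in the plane and analytic obstacles, (i) and (ii) go back to Lewy and Stampacchia \cite{LS69}. Kinderlehrer extended the topological statement to quasi-linear equations \cite{Ki71} and the analyticity to minimal surfaces \cite{Ki73}; see also \cite{CR} and the accounts in \cite{Fr,KS}. These works use that the gradient of a solution of an elliptic equation in two variables is an open map, which fails in more variables. For $n\geq3$, Sakaguchi \cite{Sak} proved that the coincidence set is star-shaped under additional conditions on the obstacle. To the best of our knowledge, for general concave obstacles and $n\geq 3$ neither the connectedness of $\Lambda_u$ nor the absence of singular points was known, even for the Laplacian.

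The proof is organized around the second largest eigenvalue $\lambda_2$ of $D^2u$. On the fixed boundary, if this is smooth and positively curved, and on the regular part of the free boundary, $D^2u$ is negative definite on the tangent hyperplane. Hence $\lambda_2<0$ there. We then use three facts.
\begin{itemize}
\item[(1)] As long as it is positive, $-\lambda_2$ obeys a minimum principle. This requires no structural condition on $F$.
\item[(2)] If $\lambda_2<0$ outside $\Lambda_u$, then the Jacobian of $\nabla u$ has opposite signs on the two sides of the free boundary, and a degree count gives \eqref{e:incl}.
\item[(3)] The identity \eqref{e:incl} is incompatible with a polynomial blow-up.
\end{itemize}
Together they allow us to deform the radial problem into the given one without ever meeting a singular point.

The idea of studying the gradient map comes from the planar theory. Fact (1) has predecessors in the theorems of Lewy \cite{Le} and of Gleason and Wolff \cite{GW} on the Hessian determinant of harmonic functions. Combining a maximum principle for the Hessian with a deformation is the method used for convexity problems by Caffarelli and Friedman \cite{CF} and by Korevaar and Lewis \cite{KL}. The local input in (3) is the blow-up analysis of \cite{FGS}.

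We give two applications. The first concerns Coulomb gases. Let $\mathsf g(x):=|x|^{2-n}$ if $n\geq3$ and $\mathsf g(x):=-\log|x|$ if $n=2$. The equilibrium measure $\mu_V$ of a potential $V$ is the probability measure minimizing
\[
\iint\mathsf g(x-y)\,d\mu(x)\,d\mu(y)+2\int V\,d\mu .
\]
The regularity of the boundary of its support is a standing assumption in the study of fluctuations (see, e.g., \cite{LeS}). For logarithmic gases on the line, convexity of $V$ is the standard condition ensuring that the support is one interval with regular edges. The same criterion holds for Coulomb gases in every dimension.

\begin{theorem}\label{t:coulomb}
Let $n\geq2$ and $V\in C^\infty(\R^n)$, with $D^2V>0$ and $V(x)\to+\infty$ as $|x|\to\infty$. Then $\mu_V=c_n\Delta V\,\chi_\Sigma\,dx$, where $\Sigma$ is a smooth compact domain diffeomorphic to a closed ball. If $V$ is analytic, so is $\de\Sigma$.
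\end{theorem}

The second concerns thin obstacles. Barrios, Figalli and Ros-Oton \cite{BFR} proved that for strictly superharmonic obstacles the only possible singular points are the quadratic ones. For concave obstacles we rule these out as well.

\begin{theorem}\label{t:thin}
Let $n\geq2$ and $\psi\in C^\infty(\R^n)$, with $D^2\psi<0$, $\max\psi>0$ and $\{\psi\geq0\}$ bounded. Let $u$ be the solution of
\[
\min\{(-\Delta)^{1/2}u,\ u-\psi\}=0\quad\text{in }\R^n,\qquad u(x)\to0\quad\text{as }|x|\to\infty.
\]
Then every free boundary point is regular, and $\{u=\psi\}$ is a smooth compact domain diffeomorphic to a closed ball.
\end{theorem}

For $n=2$ this says that a smooth, strongly convex rigid punch, pressed without friction into an isotropic elastic half-space, touches it along a smooth topological disc. For quadratic profiles this disc is Hertz's ellipse. Our argument does not cover the other fractional powers of the Laplacian.

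The paper is arranged as follows. Section~\ref{s:prel} contains the assumptions and the known results we rely on. In Section~\ref{s:hess} we prove the minimum principle (Theorem~\ref{t:min}) and the identity \eqref{e:incl} (Proposition~\ref{p:degree}). In Section~\ref{s:fb} we analyze singular and regular points and prove Theorem~\ref{t:main}. Theorems~\ref{t:coulomb} and~\ref{t:thin} are proved in Section~\ref{s:appl}.

\section{Preliminaries}\label{s:prel}

We denote by $\lambda_1(S)\geq\dots\geq\lambda_n(S)$ the eigenvalues of a symmetric matrix $S$. By the min-max principle, for every unit vector $\nu$,
\begin{equation}\label{e:minmax}
\lambda_2(S)\leq\max\{\langle S\tau,\tau\rangle:\ \tau\perp\nu,\ |\tau|=1\}.
\end{equation}
The data $(F,\Om,\psi)$ are always assumed to satisfy
\begin{itemize}
\item[(H1)] $F\in C^\infty(\R^n)$, and $\A(p)=(a_{ij}(p)):=D^2F(p)$ is positive definite for all $p$;
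\item[(H2)] $\Om\subset\R^n$ is bounded, open and convex, and $n\geq2$;
\item[(H3)] $\psi\in C^\infty(\R^n)$, $D^2\psi$ is everywhere negative definite, $\max\psi>0$, and $P:=\{\psi\geq0\}\subset\Om$.
\end{itemize}
In intermediate steps we shall also assume
\begin{itemize}
\item[(H4)] $\de\Om$ is smooth and has positive principal curvatures.
\end{itemize}

\begin{remark}
It is no restriction that $\psi$ be defined on all of $\R^n$. Suppose it is given on $\overline\Om$ and is negative on $\de\Om$. Take $\zeta\in C^\infty_c(\Om)$ equal to $1$ near $P$, and a smooth convex function $\Xi$ vanishing on $P$ with $D^2\Xi>0$ outside $P$. For large $C$ the function $\zeta\psi-C\,\Xi$ satisfies (H3). It has the same positive part as $\psi$, and hence gives the same solution.
\end{remark}

Given the minimizer $u$, we set $w:=u-\psi$ and write
\[
\Lambda_u:=\{w=0\},\qquad N_u:=\Om\setminus\Lambda_u,\qquad\Gamma_u:=\de\Lambda_u
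\]
for the \emph{coincidence set}, the \emph{non-coincidence set} and the \emph{free boundary}. We say that data $(F_k,\Om_k,\psi_k)$ \emph{converge} to $(F,\Om,\psi)$ if $F_k\to F$ and $\psi_k\to\psi$ in $C^\infty_\loc(\R^n)$, and $\overline\Om_k\to\overline\Om$ in the Hausdorff distance. The corresponding objects are denoted by $u_k$, $w_k$, $\Lambda_k$, $N_k$, $\Gamma_k$. By concavity, for large $k$ the sets $\{\psi_k\geq0\}$ lie in a fixed compact subset of $\Om$.

\begin{proposition}\label{p:basic}
There is a unique minimizer $u$ in $\KK$. It is positive in $\Om$, so that $\Lambda_u$ is a compact subset of $\{\psi>0\}$. Moreover $|\nabla u|\leq\max_P|\nabla\psi|$, $u\in C^{1,1}_\loc(\Om)\cap C^\infty(N_u)$, and
\begin{equation}\label{e:pde}
a_{ij}(\nabla u)\,\de_{ij}u=0\quad\text{in }N_u .
\end{equation}
If the data converge, then $(u_k)$ is bounded in $C^{1,1}_\loc(\Om)$, and $u_k\to u$ in $C^1_\loc(\Om)$ and in $C^\infty_\loc(N_u)$. If in addition the boundaries are smooth and converge smoothly, then $(u_k)$ is bounded in $C^3$ in a strip of fixed width along $\de\Om_k$.
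\end{proposition}

\begin{proof}
These facts are classical, see \cite{LS71,BK,Ge} and \cite[Chapter IV]{KS}. We only recall why no growth condition on $F$ and no regularity of $\de\Om$ are needed. Let $\ell:=\max_P|\nabla\psi|$, and modify $F$ outside $B_{\ell+1}$ so that its Hessian is bounded and uniformly positive. The minimizer in $H^1_0(\Om)$ of the modified problem is a nontrivial supersolution, hence is positive. Thus it does not change if $\psi$ is replaced by the $\ell$-Lipschitz function $\psi^+$.

Comparison with the affine functions of slope $\ell$ that vanish on the supporting hyperplanes of $\Om$ gives $u\leq\ell\dist(\cdot,\de\Om)$. Comparison with translates then gives $|\nabla u|\leq\ell$. So $u$ solves the variational inequality for the original $F$, and it is the minimizer by strict convexity. The remaining bounds are the interior $C^{1,1}$ estimate of \cite{BK,Ge} and the Schauder estimates \cite{GT}. Limits are identified by uniqueness.
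\end{proof}

Set $L:=a_{ij}(\nabla u)\de_{ij}$. In $N_u$ we have $Lw=-L\psi$ and, differentiating \eqref{e:pde}, $|L\de_eu|\leq C|D^2u|^2$ for every unit vector $e$. Therefore, on each compact subset of $\Om$ there are constants $c_0,C>0$ such that
\begin{equation}\label{e:Lw}
Lw\geq c_0\quad\text{and}\quad|L\de_ew|\leq C\qquad\text{in }N_u .
\end{equation}
These constants are uniform along converging data. We fix $c_1>0$, also uniform, such that $L\big(c_1|x-y|^2\big)\leq c_0/4$ for all $y$.

\begin{lemma}\label{l:elem}
The following hold.
\begin{itemize}
\item[(a)] $N_u$ is connected.
\item[(b)] If the data converge, then for large $k$ the set $\Lambda_k$ is contained in any given neighborhood of $\Lambda_u$, and contains any given compact subset of the interior of $\Lambda_u$.
\item[(c)] Under (H4), on $\de\Om$ we have $\nabla u=-|\nabla u|\,\nu_\Om\neq0$ and $\lambda_2(D^2u)<0$, where $\nu_\Om$ is the outer normal.
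\end{itemize}
\end{lemma}

\begin{proof}
(a) The set $\Om\setminus P$ is connected and contained in $N_u$. Any other component of $N_u$ would lie in $P$, and $w$ would be a positive subsolution on it with zero boundary values. This is impossible.

(b) The first assertion follows from uniform convergence. For the second, let $w_k(y)>0$. The maximum principle for $w_k-c_1|x-y|^2$ in $N_k\cap B_r(y)$ gives $\sup_{B_r(y)}w_k\geq c_1r^2$. For large $k$ this cannot happen on a ball on which $w=0$.

(c) The first assertion is Hopf's lemma. For a tangent vector $\tau$ we have $\de_{\tau\tau}u=-|\nabla u|\,\mathrm{II}(\tau,\tau)<0$, and we conclude by \eqref{e:minmax}.
\end{proof}

Finally we recall the local theory. The function $w$ solves
\[
\dv(\mathbb B\nabla w)=f\,\chi_{\{w>0\}},\qquad
\mathbb B:=\int_0^1\A(\nabla\psi+s\nabla w)\,ds,\quad f:=-a_{ij}(\nabla\psi)\de_{ij}\psi,
\]
where $\mathbb B$ is locally Lipschitz and $f$ is smooth and positive. This is the setting of \cite{FGS}, whose results read as follows.

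\begin{theorem}[\cite{FGS}]\label{t:local}
The set $\Gamma_u$ is Lebesgue negligible. At each $x_0\in\Gamma_u$ the rescalings $r^{-2}w(x_0+rx)$ converge in $C^1_\loc(\R^n)$, as $r\downarrow0$, to a function of one of the following types:
\begin{itemize}
\item[(A)] $\frac\kappa2(\langle x,\nu\rangle^+)^2$, with $\kappa>0$ and $|\nu|=1$;
\item[(B)] $\frac12\langle Qx,x\rangle$, with $Q\geq0$ and $\Tr\big[\A(\nabla\psi(x_0))\,(Q+D^2\psi(x_0))\big]=0$.
\end{itemize}
In case (A) we write $x_0\in\Reg(u)$; then $\Lambda_u$ is a $C^{1,\beta}$ domain near $x_0$, with outer normal $\nu$ at $x_0$. In case (B) we write $x_0\in\Sing(u)$.
\end{theorem}

The derivatives of $w$ vanish on $\Gamma_u$, so by the boundary Schauder estimates $w$ is $C^2$ in $N_u$ up to $\Reg(u)$. The theorem of Kinderlehrer and Nirenberg \cite{KN} then shows that $\Reg(u)$ is $C^\infty$, and analytic if $F$ and $\psi$ are. Thus part (i) of Theorem~\ref{t:main} reduces to proving that $\Sing(u)=\emptyset$.

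\section{The Hessian and the gradient image}\label{s:hess}

\subsection{A minimum principle for the second eigenvalue}
The following estimate does not involve the obstacle.

\begin{theorem}\label{t:min}
Let $D\subset\R^n$ be bounded and open, and let $v\in C^4(D)$ solve $a_{ij}(\nabla v)\de_{ij}v=0$, where $\A=(a_{ij})$ is smooth and symmetric. Assume that $|D^2v|\leq C_0$ in $D$, and that on the range of $\nabla v$
\[
C_0^{-1}I\leq\A\leq C_0I,\qquad|D\A|+|D^2\A|\leq C_0 .
\]
If $\lambda_2(D^2v)<0$ in $D$ and $\limsup_{x\to\de D}\lambda_2(D^2v(x))\leq-m<0$, then
\[
\lambda_2(D^2v)\leq-c\,m\quad\text{in }D,
\]
where $c>0$ depends only on $n$, $C_0$ and the diameter of $D$.
\end{theorem}

\begin{proof}
In this proof subscripts on $v$ denote derivatives, and $C$ depends only on $n$ and $C_0$. Set $g(x):=\A(\nabla v(x))^{-1}$, and let $-\mu(x)$ be the second largest eigenvalue of $D^2v(x)$ with respect to the scalar product $g(x)$. The function $\mu$ is continuous and positive, and the ratio $\mu/|\lambda_2(D^2v)|$ lies between $C_0^{-1}$ and $C_0$.

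We may assume that $D\subset\{x_1>0\}$ and that $x_1$ is bounded on $D$ by the diameter. Put $\eta(x):=e^{Kx_1}$. It suffices to show that $\mu\,e^{-\eta}$ has no local minimum in $D$ if $K=K(n,C_0)$ is large.

Suppose that $x_0$ is a local minimum point. Then $\bar\mu:=\mu(x_0)e^{\eta-\eta(x_0)}$ satisfies $\bar\mu\leq\mu$ near $x_0$, with equality at $x_0$. From now on $\mu$ denotes the number $\mu(x_0)$. After a linear change of variables, which changes $C_0$ by a controlled amount, we have at $x_0$
\[
\A=g=I,\qquad D^2v=\diag(m_1,-m_2,\dots,-m_n),\qquad \mu=m_2\leq\dots\leq m_n .
\]
The equation gives $m_1=m_2+\dots+m_n$, and $m_1\leq C$. Define the positive numbers
\[
d_1:=m_1+\mu,\qquad d_2:=2\mu,\qquad d_j:=m_j-\frac\mu2\quad(j\geq3).
\]
They are bounded by $C$ and satisfy
\begin{equation}\label{e:sumd}
\sum_{j\geq2}d_j=d_1-\frac{n-2}2\,\mu .
\end{equation}
Let $t$ be the symmetric matrix $t_{jk}:=v_{2jk}(x_0)$, and let $t_j$ be its $j$-th row. All quantities below are evaluated at $x_0$, unless stated otherwise.

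\smallskip
\emph{Step 1: the differentiated equation.} Write $a_{ij,k}:=\de_{p_k}a_{ij}$ and $a_{ij,kl}:=\de_{p_kp_l}a_{ij}$. Differentiating the equation we find
\begin{gather*}
\Delta v_l=-a_{ij,k}\,v_{kl}\,v_{ij},\\
\Delta v_{22}=-2a_{ij,k}\,v_{k2}\,t_{ij}-a_{ij,k}\,t_{2k}\,v_{ij}-a_{ij,kl}\,v_{k2}\,v_{l2}\,v_{ij}.
\end{gather*}
Since $v_{k2}=-\mu\delta_{k2}$ and $|D^2v|\leq Cm_1$, we get
\begin{equation}\label{e:diff}
|\Tr t|\leq C\mu\,m_1,\qquad|\Delta v_{22}|\leq C\big(\mu|t|+|t_2|+\mu\big).
\end{equation}
The first identity also gives $|\Delta\nabla v|\leq C$. Hence
\begin{equation}\label{e:g}
|\nabla g|\leq Cm_1,\qquad|\Delta g|\leq C .
\end{equation}

\smallskip
\emph{Step 2: the touching conditions.} Consider the matrix field $W:=D^2v+\bar\mu\,g$. It has at most one positive eigenvalue near $x_0$, because $\bar\mu$ lies below the function $\mu$. Moreover
\[
W(x_0)=\diag(d_1,0,\mu-m_3,\dots,\mu-m_n),
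\]
and by \eqref{e:g}
\begin{equation}\label{e:dW}
\nabla W_{2j}=t_j+\delta_{2j}\,\mu\nabla\eta+O(\mu\,m_1).
\end{equation}
Since $W_{11}>0$, the Schur complement
\[
W'_{jk}:=W_{jk}-\frac{W_{1j}W_{1k}}{W_{11}},\qquad j,k\geq2,
\]
is negative semidefinite near $x_0$.

Fix $k$ and real numbers $b_3,\dots,b_n$, and set $\xi(s):=e_2+s\sum_{j\geq3}b_je_j$. The function $s\mapsto\langle W'(x_0+se_k)\xi(s),\xi(s)\rangle$ is nonpositive and vanishes at $s=0$. Its Taylor expansion gives $\de_kW_{22}=0$ and
\begin{equation}\label{e:second}
\frac12\de_{kk}W_{22}-\frac{(\de_kW_{12})^2}{d_1}+\sum_{j\geq3}\Big(2b_j\,\de_kW_{2j}-(m_j-\mu)b_j^2\Big)\leq0 .
\end{equation}
By \eqref{e:dW}, the first condition yields
\begin{equation}\label{e:t2}
t_2=-\mu\nabla\eta+O(\mu).
\end{equation}

In \eqref{e:second} choose $b_j=t_{jk}/d_j$. Write $\de_kW_{2j}=t_{jk}+E$ with $|E|\leq C\mu$, and note that $m_j-\mu=d_j-\mu/2$. The $j$-th term of the sum equals
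\[
\frac{t_{jk}^2}{d_j}+2b_jE+\frac\mu2\,b_j^2\ \geq\ \frac{t_{jk}^2}{d_j}-\frac{2E^2}\mu\ \geq\ \frac{t_{jk}^2}{d_j}-C\mu .
\]
Since $m_1\leq d_1$, \eqref{e:dW} also gives $|\nabla W_{12}|^2/d_1\leq|t_1|^2/d_1+C\mu(1+|t|)$. Summing \eqref{e:second} over $k$, we obtain
\begin{equation}\label{e:upper}
\Delta W_{22}\leq\frac{2|t_1|^2}{d_1}-2\sum_{j\geq3}\frac{|t_j|^2}{d_j}+C\mu(1+|t|).
\end{equation}

On the other hand,
\[
\Delta W_{22}=\Delta v_{22}+\mu\big(\Delta\eta+|\nabla\eta|^2\big)+2\mu\langle\nabla\eta,\nabla g_{22}\rangle+\mu\,\Delta g_{22}.
\]
By \eqref{e:t2} we have $\mu|\nabla\eta|^2\geq2|t_2|^2/d_2-C\mu(1+|\nabla\eta|)$. Together with \eqref{e:diff}, \eqref{e:g} and \eqref{e:t2}, this gives
\begin{equation}\label{e:lower}
\Delta W_{22}\geq\mu\,\Delta\eta+\frac{2|t_2|^2}{d_2}-C\mu\big(1+|\nabla\eta|+|t|\big).
\end{equation}
Setting $G:=\sum_{j\geq2}|t_j|^2/d_j$, we deduce from \eqref{e:upper} and \eqref{e:lower} that
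\begin{equation}\label{e:key}
\mu\,\Delta\eta+2\Big(G-\frac{|t_1|^2}{d_1}\Big)\leq C\mu\big(1+|\nabla\eta|+|t|\big).
\end{equation}

\smallskip
\emph{Step 3: the sign of the third order terms.} Let $d:=\sum_{j\geq2}d_j$. By the Cauchy--Schwarz inequality and the symmetry of $t$,
\[
(t_{11}-\Tr t)^2=\Big(\sum_{j\geq2}t_{jj}\Big)^2\leq d\sum_{j\geq2}\frac{t_{jj}^2}{d_j},
\qquad
\sum_{j\geq2}t_{1j}^2\leq d\sum_{j\geq2}\frac{t_{j1}^2}{d_j}.
\]
Adding these, $|t_1|^2\leq d\,G+2|\Tr t|\,|t|$. In view of \eqref{e:sumd} and \eqref{e:diff},
\[
2\Big(G-\frac{|t_1|^2}{d_1}\Big)\geq(n-2)\,\mu\,\frac G{d_1}-C\mu|t| .
\]
Therefore \eqref{e:key} becomes
\begin{equation}\label{e:final}
\Delta\eta+(n-2)\frac G{d_1}\leq C\big(1+|\nabla\eta|+|t|\big).
\end{equation}

The matrix $t$ is determined by its trace and by the rows $t_2,\dots,t_n$, so $|t|\leq C(1+\sum_{j\geq2}|t_j|)$. If $n=2$, then $|t|\leq C(1+|\nabla\eta|)$ by \eqref{e:t2}. If $n\geq3$, then $|t|\leq C(1+\sqrt{G/d_1})$ because the $d_j$ are bounded, and this term is absorbed by the left-hand side of \eqref{e:final}. In both cases $\Delta\eta\leq C(1+|\nabla\eta|)$.

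In the original variables this reads $a_{11}K^2\eta\leq C(1+K\eta)$. Since $\eta\geq1$, it fails for large $K$.
\end{proof}

\subsection{The gradient image}
We now return to the obstacle problem, and turn the sign of $\lambda_2$ into a global property.

\begin{proposition}\label{p:degree}
Assume (H1)--(H4) and $\lambda_2(D^2u)<0$ in $N_u$. Then \eqref{e:incl} holds.
\end{proposition}

\begin{proof}
The map $X:=-\nabla u$ is Lipschitz on $\overline\Om$. In the interior of $\Lambda_u$ it coincides with $-\nabla\psi$, which is injective and has positive Jacobian. In $N_u$ the equation \eqref{e:pde} forces $\lambda_1(D^2u)>0$. So there $DX$ has one negative and $n-1$ positive eigenvalues, and $X$ is a local diffeomorphism with negative Jacobian.

The compact set $Z:=X(\de\Om\cup\Gamma_u)$ is negligible. If $q\notin Z$, then $X^{-1}(q)$ is finite, and the Brouwer degree is
\begin{equation}\label{e:deg}
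\deg(X,\Om,q)=\#\big(X^{-1}(q)\cap\Lambda_u\big)-\#\big(X^{-1}(q)\cap N_u\big).
\end{equation}

By Lemma~\ref{l:elem}(c), $X=|\nabla u|\,\nu_\Om$ on $\de\Om$. The Gauss map $\nu_\Om$ is an orientation preserving diffeomorphism onto the unit sphere. Hence $X|_{\de\Om}$ is an orientation preserving parametrization of a radial graph over the sphere. The degree depends only on the boundary values, so it equals $1$ inside this graph and $0$ outside. In particular it is nonnegative.

By \eqref{e:deg}, every $q\in X(N_u)\setminus Z$ therefore belongs to $X(\Lambda_u)$. Since $X(N_u)$ is open, $Z$ is negligible and $X(\Lambda_u)$ is closed, we conclude that $X(N_u)\subset X(\Lambda_u)$. As $\nabla u=\nabla\psi$ on $\Lambda_u$, this is \eqref{e:incl}.
\end{proof}

\section{Regularity of the free boundary}\label{s:fb}

\subsection{Singular free boundary points}
We state the first lemma in a form that also applies to thin obstacles.

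\begin{lemma}\label{l:proj}
Let $\psi\in C^\infty(\R^n)$ with $D^2\psi<0$. Let $u$ be of class $C^1$ near a set $\Lambda$, with $\nabla u=\nabla\psi$ on $\Lambda$, and let $x_0\in\Lambda$. Assume that $\nabla u(x)\in\nabla\psi(\Lambda)$ for all $x$ near $x_0$, and that for a symmetric matrix $Q$
\begin{equation}\label{e:exp}
\nabla(u-\psi)(x)=Q(x-x_0)+o(|x-x_0|).
\end{equation}
Then $Q+D^2\psi(x_0)\leq0$.
\end{lemma}

\begin{proof}
Take $x_0=0$ and set $M:=-D^2\psi(0)$. For $e\in\R^n$ and small $r>0$ there is $x_r\in\Lambda$ such that
\[
\nabla\psi(x_r)=\nabla u(re)=\nabla\psi(0)+r(Q-M)e+o(r).
\]
The map $\nabla\psi$ is a diffeomorphism of $\R^n$ onto its image, so $x_r=r(I-M^{-1}Q)e+o(r)$. Since $\nabla(u-\psi)(x_r)=0$, \eqref{e:exp} gives $Q(I-M^{-1}Q)e=0$.

As $e$ is arbitrary, $Q=QM^{-1}Q$. Thus $M^{-1/2}QM^{-1/2}$ is an orthogonal projection, and $Q\leq M$.
\end{proof}

\begin{proposition}\label{p:nosing}
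Assume (H1)--(H3). If \eqref{e:incl} holds, then $\Sing(u)=\emptyset$.
\end{proposition}

\begin{proof}
Let $x_0\in\Sing(u)$ and let $Q$ be as in Theorem~\ref{t:local}. By Lemma~\ref{l:proj}, $S:=Q+D^2\psi(x_0)\leq0$. Since $\Tr[\A(\nabla\psi(x_0))S]=0$, we have $S=0$. Hence $Q$ is positive definite, and $x_0$ is an isolated point of $\Lambda_u$.

It follows that $\nabla\psi(x_0)$ is an isolated point of $\nabla\psi(\Lambda_u)$. By \eqref{e:incl} and continuity, $\nabla u$ is constant near $x_0$, so $u$ coincides there with an affine function $l$. Now $L(u-l)=0$ in the connected set $N_u$, where $L$ has smooth coefficients. By unique continuation \cite{Ar}, $u=l$ in $N_u$. The boundary condition forces $l=0$, which contradicts $u>0$.
\end{proof}

\subsection{Regular free boundary points}
We need the behavior near a regular point to be stable under perturbation of the data. Part (a) below is the usual directional monotonicity argument (see \cite{Ca98}).

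\begin{lemma}\label{l:stab}
Let the data converge, and let $x_0\in\Reg(u)$, with normal $\nu$. Let $m>0$ be such that $D^2\psi(x_0)\leq-2mI$. Then there is $\rho>0$ such that, for all large $k$,
\begin{itemize}
\item[(a)] $\de_ew_k\geq0$ in $B_\rho(x_0)$ for all unit vectors $e$ with $\langle e,\nu\rangle\geq1/2$;
\item[(b)] $\lambda_2(D^2u_k)\leq-m$ in $N_k\cap B_\rho(x_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $x_0=0$, and fix $\delta\in(0,1/2]$ to be chosen later. The constants $C$ below do not depend on $\delta$ or $k$. For $r\in(0,\delta)$ and a unit vector $e$ with $\langle e,\nu\rangle\geq\delta$, set
\[
z:=\frac r\delta\,\de_ew_k-w_k .
\]
If $w_k$ is replaced by the blow-up $\frac\kappa2(\langle x,\nu\rangle^+)^2$, this expression is nonnegative in $B_r$. Let $L_k:=\sum_{i,j}\de_{p_ip_j}F_k(\nabla u_k)\de_{ij}$. By Theorem~\ref{t:local}, Proposition~\ref{p:basic} and \eqref{e:Lw}, we can fix $r$ so small that, for all large $k$ and all such $e$,
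\[
z\geq-\frac{c_1}4\,r^2\quad\text{in }\overline B_r,\qquad L_kz\leq\frac{Cr}\delta-c_0\leq-\frac{c_0}2\quad\text{in }N_k\cap B_r .
\]
Note that $z=0$ on $\Lambda_k$. For $y\in N_k\cap B_{r/2}$, the function $z+c_1|x-y|^2$ is a supersolution in $N_k\cap B_r$ with nonnegative boundary values. Hence $z(y)\geq0$. Thus $\de_ew_k\geq0$ in $B_{r/2}$, which implies (a).

Let $\tau\perp\nu$ be a unit vector. Choosing $e=\delta\nu\pm\sqrt{1-\delta^2}\,\tau$, we get
\[
|\de_\tau w_k|\leq2\delta|\nabla w_k|\leq C\delta\dist(\cdot,\Lambda_k)\quad\text{in }B_{r/2}.
\]
Put $\rho:=r/8$. By Lemma~\ref{l:elem}(b), $\Lambda_k$ meets $B_\rho$ for large $k$. If $x\in N_k\cap B_\rho$ and $d:=\dist(x,\Lambda_k)$, then $d\leq2\rho$ and $B_d(x)\subset N_k\cap B_{r/2}$. On this ball $|\de_\tau w_k|\leq C\delta d$ and $|L_k\de_\tau w_k|\leq C$. The interior gradient estimate gives
\[
|\nabla\de_\tau w_k(x)|\leq C(\delta+d)\leq C\delta .
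\]
Hence, for large $k$, $\de_{\tau\tau}u_k(x)\leq-2m+C\delta$ for all unit vectors $\tau\perp\nu$. For small $\delta$, (b) follows from \eqref{e:minmax}.
\end{proof}

Given an open set $O\subset\R^n$, we call two compact subsets of $O$ \emph{equivalent in $O$} if one is mapped onto the other by a diffeomorphism of $\R^n$ which is the identity outside a compact subset of $O$.

\begin{lemma}\label{l:top}
Let $w_k$ be nonnegative $C^1$ functions on an open set $O$, whose zero sets $\Lambda_k$ are smooth compact domains. Let $\Lambda\subset O$ be a smooth compact domain. Assume that $\Lambda_k$ approaches $\Lambda$ as in Lemma~\ref{l:elem}(b), and that the conclusion of Lemma~\ref{l:stab}(a) holds at each $x_0\in\de\Lambda$, with $\nu$ the outer normal. Then $\Lambda_k$ is equivalent to $\Lambda$ in $O$ for large $k$.
\end{lemma}

\begin{proof}
By compactness we can find a collar
\[
\{z+s\nu(z):\ z\in\de\Lambda,\ |s|\leq\eps\}\subset O
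\]
with the following property. For large $k$, near each normal segment, $w_k$ is nondecreasing in all the directions of a cone of fixed opening about $\nu(z)$. For large $k$ the sets $\Lambda_k$ and $\Lambda$ agree outside the part of the collar where $|s|<\eps/2$. So each segment meets $\de\Lambda_k$.

At an intersection point, the backward cone lies in $\Lambda_k$ and the open forward cone lies in its complement. Thus the intersection is unique and transversal, and $\de\Lambda_k$ is a smooth graph $s=s_k(z)$. Sliding along the segments gives the required diffeomorphism.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
\emph{Step 1: the deformation.} Assume first (H4). After a translation, $\psi(0)>0$. Choose radii $r_0$ and $R$ such that $\overline B_{r_0}\subset\{\psi>0\}$ and $\Om\subset B_R$. For $t\in[0,1]$ define
\begin{gather}
F_t(p):=(1-t)\frac{|p|^2}2+tF(p),\qquad\Om_t:=(1-t)B_R+t\,\Om,\notag\\
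\psi_t(x):=(1-t)\big(r_0^2-|x|^2\big)+t\,\psi(x).\label{e:path}
\end{gather}
We have $\{\psi_t\geq0\}\subset P\subset\Om\subset\Om_t$ and $\{\psi_t>0\}\subset\{\psi>0\}$. These data satisfy (H1)--(H4), and $\de\Om_t$ depends smoothly on $t$. Let $u_t$, $\Lambda_t$, $N_t$, $\Gamma_t$ be the corresponding objects, and set
\[
\mathcal T:=\{t\in[0,1]:\ \lambda_2(D^2u_t)<0\text{ in }N_t\}.
\]
By Propositions~\ref{p:degree} and~\ref{p:nosing}, if $t\in\mathcal T$ then $u_t$ satisfies \eqref{e:incl} and $\Sing(u_t)=\emptyset$. We show that $\mathcal T=[0,1]$.

\smallskip
\emph{Step 2: $0\in\mathcal T$.} By uniqueness $u_0$ is radial, and $N_0$ is connected. Hence $\Lambda_0$ is a closed ball. Its radius is positive, since otherwise $u_0$ would be harmonic in $B_R$, and so would vanish. In $N_0$ the function $u_0$ is a positive multiple of $\mathsf g$ plus a constant, and $D^2\mathsf g$ has $n-1$ negative eigenvalues.

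\smallskip
\emph{Step 3: $\mathcal T$ is open.} Let $t\in\mathcal T$. Suppose that there are $t_k\to t$ and $x_k\in N_{t_k}$ with $\lambda_2(D^2u_{t_k}(x_k))\geq0$. Up to a subsequence $x_k\to x$, and by Lemma~\ref{l:elem}(b) we have $x\in N_t\cup\de\Om_t\cup\Gamma_t$.

If $x\in N_t\cup\de\Om_t$, then $D^2u_{t_k}(x_k)\to D^2u_t(x)$ by Proposition~\ref{p:basic}. This contradicts $t\in\mathcal T$ or Lemma~\ref{l:elem}(c). If $x\in\Gamma_t$, then $x$ is a regular point, and we contradict Lemma~\ref{l:stab}(b).

\smallskip
\emph{Step 4: $\mathcal T$ is closed.} Let $t_k\in\mathcal T$ and $t_k\to t$. All points of $\Gamma_{t_k}$ are regular. We apply Lemma~\ref{l:stab}(b) to the constant sequence equal to $u_{t_k}$. It shows that $\lambda_2(D^2u_{t_k})\leq-m$ at the points of $N_{t_k}$ close to $\Gamma_{t_k}$. Here $m>0$ depends only on the concavity of the obstacles on $P$, and not on $k$.

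By Lemma~\ref{l:elem}(c) and Proposition~\ref{p:basic}, after decreasing $m$, the same bound holds on $\de\Om_{t_k}$ for all $k$. The gradients and Hessians of the $u_{t_k}$ are uniformly bounded. Theorem~\ref{t:min} therefore gives
\[
\lambda_2(D^2u_{t_k})\leq-c\,m\quad\text{in }N_{t_k},
\]
with $c$ independent of $k$. Letting $k\to\infty$, we obtain $t\in\mathcal T$.

\smallskip
Thus $\mathcal T=[0,1]$, which proves (i) and (iii) under (H4). Every $\Lambda_t$ is now a smooth compact domain. By Lemmas~\ref{l:elem}(b), \ref{l:stab}(a) and~\ref{l:top}, its equivalence class in $\{\psi>0\}$ is locally constant in $t$. Since $\Lambda_0$ is a ball, (ii) follows.

\smallskip
\emph{Step 5: general convex domains.} Approximate $\Om$ by domains $\Om_k\supset\Om$ satisfying (H4), keeping $F$ and $\psi$ fixed. The inequality $\lambda_2(D^2u_k)<0$ gives $\lambda_2(D^2u)\leq0$ in $N_u$.

For $x\in\Om$ there are points $x_k\in\Lambda_k$ with $\nabla u_k(x)=\nabla\psi(x_k)$. Any limit point of $(x_k)$ lies in $\Lambda_u$, so \eqref{e:incl} holds for $u$. This proves (iii), and Proposition~\ref{p:nosing} gives (i). Finally, by Lemmas~\ref{l:elem}(b), \ref{l:stab}(a) and~\ref{l:top}, $\Lambda_u$ is equivalent in $\{\psi>0\}$ to $\Lambda_k$ for large $k$. This gives (ii).\qed

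\section{Equilibrium measures and thin obstacles}\label{s:appl}

\subsection{Coulomb equilibrium measures}
A far level set of the equilibrium potential serves as the convex domain.

\begin{proof}[Proof of Theorem~\ref{t:coulomb}]
Being convex and coercive, $V$ grows at least linearly. Hence $\mu_V$ exists, is unique and has compact support. Its potential $h:=\mathsf g*\mu_V\in H^1_\loc(\R^n)$ satisfies $h\geq c-V$ quasi-everywhere for some constant $c$, with equality $\mu_V$-almost everywhere. Consequently, in every bounded domain $h$ solves the obstacle problem for the Dirichlet energy, with obstacle $c-V$ and its own boundary values (see \cite[Chapter 2]{Se}).

Let $\gamma_R$ be the value of $\mathsf g$ on $\de B_R$. As $R\to\infty$, the functions $R^{n-2}(h(R\,\cdot)-\gamma_R)$ converge to $\mathsf g-\gamma_1$ in $C^2_\loc(\R^n\setminus\{0\})$. Thus for large $R$ the set $\Om:=\{h>\gamma_R\}$ is, after dilation, a small $C^2$ perturbation of a ball. In particular it is convex.

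Set $\psi:=c-V-\gamma_R$. The set $\{\psi\geq0\}$ lies in a ball of radius $C\log R$, hence in $\Om$. Moreover $\max\psi>0$, since $\psi=h-\gamma_R>0$ holds $\mu_V$-almost everywhere. So Theorem~\ref{t:main} applies to $u=h-\gamma_R$, with $F(p)=|p|^2/2$. Since $-\Delta h=\Delta V\chi_{\Lambda_u}$, the statement holds with $\Sigma=\Lambda_u$.
\end{proof}

\subsection{The half-Laplacian}
Let $\psi$ and $u$ be as in Theorem~\ref{t:thin}. We keep the notation $w$, $\Lambda_u$, $N_u$, $\Gamma_u$, now with $\Om=\R^n$. Since $u>0$, only the positive part of $\psi$ matters.

By \cite{Si,CSS}, $u$ is semiconvex and of class $C^{1,1/2}$, with bounds that are uniform on compact families of obstacles. Moreover $u=U(\cdot,0)$, where
\[
U(x,y):=\int_{\R^n}\frac{\sigma(z)\,dz}{(|x-z|^2+y^2)^{(n-1)/2}},\qquad(x,y)\in\R^n\times\R,
\]
and $\sigma\geq0$ is bounded, not identically zero, and vanishes outside $\Lambda_u$. The function $U$ is Lipschitz and superharmonic in $\R^{n+1}$, and harmonic outside $\Lambda_u\times\{0\}$. A direct computation gives
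\begin{equation}\label{e:lapu}
\Delta u(x)=(n-1)\int_{\R^n}\frac{\sigma(z)\,dz}{|x-z|^{n+1}}\qquad\text{for }x\in N_u .
\end{equation}
The right-hand side is bounded below by a positive constant on bounded subsets of $N_u$.

We use the following known description of the free boundary. The dichotomy and case (B) are proved in \cite{BFR}, under the assumption that $\Delta\psi\leq-c<0$ in $\{\psi>0\}$. Case (A) is in \cite{CSS}, and the $C^\infty$ regularity in \cite{JN,KRS}.

\begin{theorem}\label{t:bfr}
At each $x_0\in\Gamma_u$ one of the following holds.
\begin{itemize}
\item[(A)] The point is regular. Near $x_0$ the set $\Lambda_u$ is a smooth domain, with outer normal $\nu$ at $x_0$. There are $r_i\downarrow0$ and $b_i>0$ with $r_i/b_i\to0$ such that, uniformly in the unit ball of $\R^{n+1}$,
\[
b_i^{-1}\,\nabla_x(U-\psi)(x_0+r_ix,r_iy)\to\nu\,\mathrm{Re}\big(\langle x,\nu\rangle+\mathrm i|y|\big)^{1/2}.
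\]
\item[(B)] There is a matrix $Q\geq0$, $Q\neq0$, such that $w(x_0+x)=\frac12\langle Qx,x\rangle+o(|x|^2)$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:thin}]
\emph{Step 1: the gradient image.} For large $k$ we apply Theorem~\ref{t:main} in the ball $B_k\subset\R^{n+1}$, with the Dirichlet energy and the obstacle
\[
\Psi_k(x,y):=\psi(x)-k\,y^2 .
\]
Let $U_k$ be the solution. We have $U(x,y)\geq\psi(x)-C|y|\geq\Psi_k(x,y)-C/k$, and $U$ is nonnegative and superharmonic. Therefore $U_k\leq U+C/k$. Conversely, $U-U_k$ is subharmonic outside $\Lambda_u\times\{0\}$, nonpositive on this set, and at most $C/k$ on $\de B_k$. Hence $|U_k-U|\leq C/k$ in $B_k$.

Let $(x_k,y_k)$ be coincidence points of $U_k$. Then $k\,y_k^2\leq\psi(x_k)$ and $U_k(x_k,y_k)\leq\psi(x_k)$. So the sequence is bounded, and its limit points lie in $\Lambda_u\times\{0\}$.

Consequently, if $x\in N_u$, then $U_k$ is harmonic in a fixed neighborhood of $(x,0)$ for large $k$, and $\nabla_xU_k(x,0)\to\nabla u(x)$. By \eqref{e:incl}, $\nabla_xU_k(x,0)=\nabla\psi(x_k)$ for some coincidence point $(x_k,y_k)$ of $U_k$. Passing to the limit,
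\[
\nabla u(\R^n)\subset\nabla\psi(\Lambda_u).
\]

\smallskip
\emph{Step 2: all points are regular.} Suppose that (B) holds at $x_0$. Since $w$ is semiconvex and $C^1$, the expansion can be differentiated, and \eqref{e:exp} holds. Lemma~\ref{l:proj} gives $Q+D^2\psi(x_0)\leq0$.

On the other hand, choose a closed ball on which $\langle Qx,x\rangle>0$. For small $r$ the rescalings $r^{-2}w(x_0+rx)$ are positive on this ball. By \eqref{e:lapu}, their Laplacian there is at least $c-\Delta\psi(x_0+rx)$, with $c>0$ independent of $r$. Letting $r\downarrow0$ we find $\Tr(Q+D^2\psi(x_0))\geq c$, a contradiction.

\smallskip
\emph{Step 3: the topology.} Consider the obstacles $\psi_t$ in \eqref{e:path} and the corresponding solutions $u_t$, with extensions $U^t$. By Step 2, each coincidence set $\Lambda_t$ is a smooth compact domain. By \eqref{e:lapu}, $w_t:=u_t-\psi_t$ is strictly subharmonic in $N_t$, so $N_t$ has no bounded component. Since $u_0$ is radial, $\Lambda_0$ is a ball. It remains to check the hypotheses of Lemma~\ref{l:top} along any sequence $t_k\to t$.

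By comparison, $u_{t_k}\to u_t$ uniformly. By the uniform $C^{1,1/2}$ bound, the gradients $\nabla u_{t_k}$ converge uniformly, and so do their harmonic extensions $\nabla_xU^{t_k}$. Since $\Delta w_{t_k}\geq-\Delta\psi_{t_k}\geq c$ on bounded subsets of $N_{t_k}$, the proof of Lemma~\ref{l:elem}(b) applies.

For the directional monotonicity we use the barrier of \cite{ACS,CSS}. Let $x_0\in\Gamma_t$, and let $\nu$, $r_i$, $b_i$ be as in Theorem~\ref{t:bfr}(A). For a unit vector $e\in\R^n$ with $\langle e,\nu\rangle\geq1/2$, set
\[
h(x,y):=b_i^{-1}\,\de_e\big(U^{t_k}-\psi_{t_k}\big)(x_0+r_ix,r_iy),\qquad y_0:=\big(32(n+1)\big)^{-1/2}.
\]
The function $h$ vanishes on the rescaled coincidence set $\Lambda'\subset\{y=0\}$, and $|\Delta h|\leq Cr_i^2/b_i$ outside $\Lambda'$. The limit profile in (A) has nonnegative component along $e$, and this component is bounded away from zero for $|y|\geq y_0$. Hence we can fix $\gamma>0$ and then $i$ so that, for all large $k$ and all such $e$, in the unit ball
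\[
\Delta h\leq\gamma\ \text{ outside }\Lambda',\qquad h\geq-\gamma,\qquad h\geq\gamma\ \text{ where }|y|\geq y_0 .
\]
Given $|\bar x|<1/2$, the function
\[
h+32\gamma\big(|x-\bar x|^2-(n+1)y^2\big)
\]
is superharmonic in $\{|x-\bar x|<1/4,\ |y|<y_0\}\setminus\Lambda'$, and it is nonnegative on the boundary of this set. Therefore $h(\bar x,0)\geq0$. This means that $\de_ew_{t_k}\geq0$ in $B_{r_i/2}(x_0)$.

By Lemma~\ref{l:top}, the equivalence class of $\Lambda_t$ in $\R^n$ is locally constant in $t$. Hence $\Lambda_u=\Lambda_1$ is diffeomorphic to a closed ball.
\end{proof}

\end{document}
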